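\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Real numbers of linear complexity are not $T$-numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider real numbers whose expansion in an integer base has linear block complexity.
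Adamczewski and Bugeaud showed that an irrational number of this kind is a Liouville number,
an $S$-number or a $T$-number in Mahler's classification. It has remained open whether the
third case occurs. We prove that it does not: unless such a number $\xi$ is a Liouville
number, its exponents satisfy $w_n(\xi)=O(n)$. Becker's conjecture on automatic numbers is a
special case. The main tool is a zero estimate for algebraic functions whose constant does not
depend on the number of branches. We obtain it from the theory of holomorphic motions.
\end{abstract}

\maketitle

{\footnotesize Math Subject Classification 2020: 11J82, 11A63, 68R15, 30C62}

\section{Mahler's exponents and numbers of linear complexity}\label{intro}

For a real number $\xi$ and an integer $n\ge1$, Mahler's exponent $w_n(\xi)$ is the supremum
of those $w$ for which
\[
0<|P(\xi)|\le H(P)^{-w}
\]
holds for infinitely many $P\in\Z[Y]$ of degree at most $n$. Here $H$ is the naive height.
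Koksma's exponent $w_n^*(\xi)$ is defined in the same way from
$0<|\xi-\alpha|\le H(\alpha)^{-w-1}$, with $\alpha$ algebraic of degree at most $n$. For
transcendental $\xi$ one has
\begin{equation}\label{koksma}
n\le w_n(\xi)\le w_n^*(\xi)+n-1.
\end{equation}
A transcendental number is an \emph{$S$-number} if $w_n(\xi)/n$ is bounded, a
\emph{$U$-number} if some $w_n(\xi)$ is infinite, and a \emph{$T$-number} otherwise. The
Liouville numbers are those with $w_1(\xi)=\infty$. Transcendental numbers from different
classes are algebraically independent. All of this can be found in~\cite{Bu}.

Fix an integer $b\ge2$. After subtracting an integer we may write
\[
\xi=\sum_{i\ge0}a_ib^{-i},\qquad a_i\in\{0,\dots,b-1\},\qquad\text{and we put}\qquad
\xi_s=\sum_{i<s}a_ib^{-i}.
\]
Let $p(N)$ be the number of distinct factors of length $N$ of the word
$\mathbf a=a_0a_1\cdots$. We say that $\xi$ has \emph{linear complexity} in base $b$ if
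$p(N)=O(N)$. This uncountable class contains the Sturmian numbers and, by Cobham~\cite{Co},
the automatic numbers. Adamczewski and Bugeaud~\cite{AB07} deduced from the Subspace Theorem
that its irrational members are transcendental. In~\cite{AB11} they made this quantitative.

\begin{theorem}[Adamczewski, Bugeaud]\label{known}
Let $\xi$ be irrational and of linear complexity. Then either $\xi$ is a Liouville number, or
there is $c>0$ with
\begin{equation}\label{quasi}
w_n(\xi)\le(2n)^{c\log(4n)\log\log(4n)},\qquad n\ge1,
\end{equation}
so that $\xi$ is an $S$-number or a $T$-number.
\end{theorem}

They also showed that the first case occurs exactly when the \emph{Diophantine exponent} of
$\mathbf a$ is infinite. This means that $\mathbf a$ has prefixes $UV^j$ with $|UV^j|/|UV|$
arbitrarily large. To complete the classification one has to decide between $S$ and $T$.
Becker conjectured that all irrational automatic numbers are $S$-numbers,
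see~\cite[Conjecture~4.1]{AB11}. Adamczewski and Cassaigne~\cite{AC} proved that they are not
Liouville numbers.

Better bounds than \eqref{quasi} are known when $\sum a_iz^i$ satisfies a functional equation.
Galochkin~\cite{Ga} treated Mahler equations of order one and showed, for instance, that
$\sum 2^{-2^i}$ is an $S$-number. Recently Adamczewski and Faverjon~\cite{AF} obtained
$w_n(\xi)=O(n^\tau)$ for the values of arbitrary Mahler functions, where $\tau$ is a
transcendence degree attached to the function. Nguyen~\cite{Ng} extended \eqref{quasi} to words
with approximate repetitions and to algebraic bases. For general words of linear complexity,
\eqref{quasi} appears to be the best bound in the literature.

\section{New results}

\subsection{Real numbers}

We replace \eqref{quasi} by a linear bound, which by \eqref{koksma} has the optimal order.

\begin{theorem}\label{main}
Let $\xi$ be an irrational number of linear complexity in some integer base. If $\xi$ is not a
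Liouville number, then there is a constant $C$ such that
\[
w_n(\xi)\le Cn,\qquad n\ge1.
\]
In particular, no real number of linear complexity is a $T$-number.
\end{theorem}

The word $\mathbf a$ need not be recurrent or self-similar, and it need not contain squares.
Together with the results recalled in Section~\ref{intro}, the theorem gives the complete
classification.

\begin{corollary}
An irrational number of linear complexity is an $S$-number if the Diophantine exponent of its
expansion is finite, and a Liouville number otherwise. In particular, Becker's conjecture holds.
\end{corollary}

Our proof uses compactness and gives no explicit value for $C$.

\subsection{Algebraic functions}\label{setting}

Let $\X$ be a compact Riemann surface of genus $g_\X$, and let $z$ be a meromorphic function
of degree $\delta\ge1$ on $\X$, with divisor $(z)_0-(z)_\infty$. A \emph{monomial} is a
function $x=b^{j}z^{k}$ with $j,k\in\Z$, and we write $\deg_zx=k$. Let $\dd$ be an effective
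divisor on $\X$. A function $f\in\C(\X)$ has \emph{range} $[\lambda,\mu]$ if $f=0$ or
\[
\dv f\ge\lambda(z)_0-\mu(z)_\infty-\dd.
\]
We write $f\equiv0\pmod{z^\lambda}$ if this inequality holds at the zeros of $z$.

Let $F\in\C(\X)[Y]$ be monic with $F(0)=F(1)=0$. We say that $(\X,z,\dd,F)$ has \emph{size at
most $D$} if there is a finite set $S\subset\X$ with the following properties. It contains the
support of $\dd$ and the zeros, poles and critical points of $z$. At each point outside $S$
the roots of $F$ are finite and distinct. Finally
\[
0<2g_\X-2+|S|\le\delta D,\qquad\deg\dd\le\delta D.
\]

\begin{theorem}\label{zero}
There is an absolute constant $C_0$, and for all $b,r$ there is an integer $K=K(b,r)$, with the
following property. Let $(\X,z,\dd,F)$ have size at most $D$ and let $\ell\ge KD$. Let
$x_0,\dots,x_K$ be monomials with $\deg_zx_0\ge0$, and let
$\sigma_0,\dots,\sigma_K\in\C(\X)$, where $\sigma_0$ has range $[0,\deg_zx_0]$. Assume:
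\begin{enumerate}
\item[(i)] The pairs $\bigl(x_{i+1}/x_i,\,(\sigma_{i+1}-\sigma_i)/x_i\bigr)$ take at most $r$
values $(X_v,W_v)$. For each of them $\ell\le\deg_zX_v\le r\ell$, and $W_v$ has range
$[0,\deg_zX_v]$.
\item[(ii)] At each zero $\pp$ of $z$, some Puiseux root $\alpha$ of $F$ satisfies
$\ord_\pp(\sigma_K-\alpha)\ge\ord_\pp x_K-\ord_\pp\dd$.
\end{enumerate}
Then there is $R\in\C(\X)$ of degree at most $C_0\delta D$ with
$R\equiv\sigma_K\pmod{z^\ell}$.
\end{theorem}

In the simplest case $\X=\mathbb P^1$ and the $\sigma_i$ are partial sums of $\sum a_jz^j$. An
algebraic function given by an equation of degree $n$ in $Y$ and $M\ge1$ in $z$ leads to size
$O(nM)$. The theorem then says that a contact of order much larger than $nM$ forces a very good
rational approximation. What matters is that $K$ depends neither on $\deg F$ nor on $\delta$.

\section{Preparatory results}

\subsection{Two elementary lemmata}

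The first lemma is a form of the familiar decomposition of a word at its special factors.

\begin{lemma}\label{markers}
Let $p(N)=O(N)$. There are an integer $r_0$ and infinite sets $T_1\supset T_2\supset\cdots$ of
non-negative integers, all containing $0$, with the following properties.
\begin{enumerate}
\item[(a)] Whether $s\in T_N$ depends only on the word $a_s\cdots a_{s+N-1}$, and at most
$r_0$ such words occur for $s\in T_N$.
\item[(b)] Consecutive elements $s<s'$ of $T_N$ satisfy $s'-s\le r_0N$, and at most $r_0$
words $a_s\cdots a_{s'-1}$ arise from them.
\item[(c)] For each $N$ there are at most $r_0$ rational numbers $w_e$ of height at most
$b^{r_0N}$ such that, for all $s<s'$ in $T_N$, the number $\xi_{s'}-\xi_s$ is a sum of at most
$r_0(1+(s'-s)/N)$ terms $\pm b^{-t}w_e$ with $s\le t\le s'+N+1$. Each $w_e$ used in this sum has
the form $b^{t}(\xi_{t}-\xi_{t'})/(1-b^{-p})$ with $t,t'\in T_N\cap[0,s']$ and $1\le p\le N+1$.
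\end{enumerate}
\end{lemma}

\begin{proof}
Call a factor \emph{special} if it is a prefix of $\mathbf a$ or can be extended to the left by
two different letters. Let $T_N$ be the set of positions at which a special factor of length $N$
starts. Prefixes of special factors are special, so the sets decrease. There are at most
$p(N+1)-p(N)+2$ special factors of length $N$, and this quantity is bounded when $p(N)=O(N)$,
by a theorem of Cassaigne~\cite{Ca}. This gives (a).

If $s\notin T_N$, then the factor of length $N$ at $s$ determines the one at $s-1$. Suppose
that $s\in T_N$, that $T_N$ misses $(s,j]$, and that the factors at $i$ and $j$ agree, where
$s<i<j$. Going backwards we find $s+j-i\in T_N$, which is absurd. So $T_N$ is infinite with
gaps at most $p(N)+1$. For the same reason, the word between $t\in T_N$ and its predecessor
$t'$ is determined by $e=a_{t-1}\cdots a_{t+N-1}$. There are boundedly many such words $e$,
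which gives (b).

Let $p$ be the least period of $e$ and put $w_e=b^t(\xi_t-\xi_{t'})/(1-b^{-p})$. By the theorem
of Fine and Wilf, the occurrences of $e$ starting in an interval of length $N/2$ form an
arithmetic progression of difference $p$. Summing these geometric progressions gives (c).
\end{proof}

Let $k$ be a field, $\G$ a multiplicative free abelian group of finite rank, and
$\val:\G\to\R$ a homomorphism. Consider formal sums $\sum c_xx$ with $c_x\in k$ which have only
finitely many terms below any given value. They form an integral domain containing $k[\G]$, and
$\val$ extends to a valuation on it. A sum is \emph{supported in} an interval if the values of
all its terms lie there.

\begin{lemma}\label{siegel}
Let $B\in\val(\G)$ be positive. Consider $h'$ linear forms in $h$ unknowns, whose coefficients
are such sums of non-negative valuation. If $j,j'$ are positive integers with $hj>h'j'$, then
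there is a non-zero vector in $k[\G]^h$, supported in $[0,jB)$, at which all forms have
valuation at least $j'B$.

In particular, for $G_1,\dots,G_h$ of non-negative valuation there is a non-zero vector
$(P_1,\dots,P_h)$ supported in $[0,hB)$ with
\begin{equation}\label{pade}
\val(P_iG_1-P_1G_i)\ge(h+1)B,\qquad1\le i\le h.
\end{equation}
\end{lemma}

\begin{proof}
Let $\val x=B$. Each class of $\G/\langle x\rangle$ has exactly $j$ elements with value in
$[0,jB)$. Allow the unknowns to use the classes in a finite set $\Phi$. Only finitely many terms
of the coefficients matter. So we get at most $h'j'|\Phi\Psi|$ linear equations over $k$ in
$hj|\Phi|$ unknowns, for a fixed finite set $\Psi$. As the group is abelian, we can make
$|\Phi\Psi|/|\Phi|$ arbitrarily close to $1$. For \eqref{pade} use $h^2>(h-1)(h+1)$.
\end{proof}

\subsection{Holomorphic motions}

We keep the notation of Section~\ref{setting}. Put $\theta=z\,d/dz$, and let $dA$ be the area
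element of the metric $|dz/z|$. Write the hyperbolic metric of $\X\setminus S$ as $\rho|dz/z|$.
By the Gauss--Bonnet formula,
\begin{equation}\label{area}
\int\rho^2\,dA\le2\pi\delta D.
\end{equation}
We regard functions on $\X\setminus S$ also as functions on its universal cover, the unit disc
$\D$.

The next lemma provides one differential equation, close to a linear one, which is satisfied by
all roots of $F$. Holomorphic motions were used for moving targets in value distribution theory
by Yamanoi~\cite{Ya}. Part (c) is a quantitative form of the fact that tangencies with a
holomorphic lamination behave like zeros of holomorphic functions, compare~\cite{BLS,EG}.

\begin{lemma}\label{motion}
There is a continuous function $V(\zeta,Y)$ on $\D\times\C$, written $V(Y)$, such that the
functions $\tau_R=\theta R-V(R)$ have the following properties, with absolute constants $C,C_0$.
\begin{enumerate}
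\item[(a)] $\tau_\alpha=0$ for every root $\alpha$ of $F$.
\item[(b)] If $Y=Y_0+\lambda(Y_1-Y_0)$, then
\[
\bigl|V(Y)-V(Y_0)-\lambda(V(Y_1)-V(Y_0))\bigr|\le
C\rho\,|Y_1-Y_0|\,|\lambda|\,\bigl(1+\bigl|\log|\lambda|\bigr|\bigr).
\]
In particular, on a disc of radius $s$ in the $Y$-plane, $V$ differs from a complex affine
function by $O(\rho s)$.
\item[(c)] If $q$ and $qR$ are holomorphic on $\X\setminus S$, then $q^2\tau_R$ is continuous.
On each hyperbolic disc of radius $\eps\le1$ in $\D$ it equals $e^sh$, with $h$ holomorphic and
$|s|\le C\eps$.
\item[(d)] If $R\in\C(\X)$ and $\tau_R=0$, then $R$ has degree at most $C_0\delta D$.
\item[(e)] Let $R\in\C(\X)$, let $t$ be a local parameter at $\pp\in S$, and let
$e_\pp=1+\ord_\pp(dz/z)$. For every Puiseux root $\alpha$ of $F$ at $\pp$ we have
$\tau_R=O(|t|^{\ord_\pp(R-\alpha)-e_\pp})$ as $t\to0$, uniformly over all lifts to $\D$.
\end{enumerate}
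\end{lemma}

Note that $e_\pp\ge0$ and $\sum_{\pp\in S}e_\pp=2g_\X-2+|S|\le\delta D$.

\begin{proof}
The roots of $F$, together with $\infty$, form a holomorphic motion of a finite set over $\D$.
By S\l odkowski's theorem~\cite{Sl} it extends to a holomorphic motion of the sphere. Thus there
are homeomorphisms $\Phi(\zeta,\cdot)$ of $\C$, holomorphic in $\zeta$, such that each root is
one of the \emph{leaves} $\zeta\mapsto\Phi(\zeta,Y)$. Define $V$ by $V(\Phi)=\theta\Phi$. Then
(a) holds.

If $\phi_0,\phi_1,\phi$ are distinct leaves, then $\lambda=(\phi-\phi_0)/(\phi_1-\phi_0)$ omits
$0$, $1$ and $\infty$. Landau's theorem gives
$|\theta\lambda|\le C\rho|\lambda|(1+|\log|\lambda||)$, which is (b). Since $V(0)=V(1)=0$, it
follows that
\begin{equation}\label{growth}
|V(Y)|\le C\rho|Y|\bigl(1+\bigl|\log|Y|\bigr|\bigr).
\end{equation}
So $\tau_R=0$ implies $|\theta R|\ll\rho(1+|R|^2)$, and (d) follows from \eqref{area} by
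computing the spherical area of $R$. For (e), apply (b) with $Y_0=\alpha$ and with $Y_1$ that one
of $0,1$ which is farther from $\alpha$. With \eqref{growth} this gives
$V(R)-V(\alpha)=O(\rho|R-\alpha|\log|1/t|)$. Now use $\rho\asymp|t|^{-e_\pp}/\log|1/t|$ and
$\theta=O(t^{1-e_\pp})\,d/dt$.

For (c) we may replace $\theta$ by $d/d\zeta$. The Beltrami coefficient $\mu$ of
$\Phi(\zeta,\cdot)$ is a holomorphic function of $\zeta$ with values in the unit ball of
$L^\infty$, see~\cite{BR}. Assume first that $\Phi$ is a smooth family of diffeomorphisms.
Differentiating $V(\zeta,\Phi)=\partial_\zeta\Phi$ with respect to $\bar\zeta$, $Y$ and $\bar Y$
gives
\[
V_{\bar\zeta}+V_{\bar Y}\overline V=0,\qquad
|V_{\bar Y}|=\frac{|\partial_\zeta\mu|}{1-|\mu|^2}\le\frac1{1-|\zeta|^2},
\]
where we used the Schwarz lemma. Hence $\partial_{\bar\zeta}\tau_R=-V_{\bar Y}\overline{\tau_R}$,
and away from the poles of $R$
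\begin{equation}\label{dbar}
|\partial_{\bar\zeta}\tau_R|\le\frac{|\tau_R|}{1-|\zeta|^2}.
\end{equation}
In general, truncate and mollify $\mu$ in the variable $Y$. The normalized solutions of the
Beltrami equation are smooth holomorphic motions, and they converge locally uniformly to $\Phi$,
see~\cite{AhB,ES}. So \eqref{dbar} holds in the sense of distributions. By \eqref{growth} the
function $f=q^2\tau_R$ is continuous at the poles of $R$, and hence it satisfies \eqref{dbar} on
all of $\D$. Move the given disc to the origin, and let $s$ be the Cauchy transform of
$\partial_{\bar\zeta}f/f$ over it, the quotient being $0$ where $f=0$. Then $|s|\le C\eps$ and
$e^{-s}f$ is holomorphic.
\end{proof}

\subsection{Potentials}\label{pot}

We now consider a sequence of such data together with numbers $\ell$ satisfying $D=o(\ell)$. The
symbols $O$ and $o$ refer to this sequence. For each term choose $\varrho>0$ and put
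$y=\ell\log(|z|/\varrho)$. Let $\langle u\rangle_y$ denote the mean of $u$ over a level set of
$y$ with respect to $|d\arg z|$. Means over annuli $y_1\le y\le y_2$ are taken with respect to
$dA$. We normalize the Laplacian so that $\Delta\log|f|=\dv f$.

Let $\lambda,\mu$ be bounded. A \emph{potential of type $[\lambda,\mu]$} is a function $u$ on
$\X$, locally a difference of subharmonic functions, such that
\[
\Delta u\ge\lambda\ell(z)_0-\mu\ell(z)_\infty-\nu
\]
for some positive measure $\nu$ of mass $o(\delta\ell)$. We also allow $u\equiv-\infty$.
Examples are $\log|f|$ for $f$ of range $[\lambda\ell,\mu\ell]$, and $y$, which has type $[1,1]$.
Types add under sums, and a maximum of potentials of one type has that type. Since $\Delta u$
has total mass zero, Jensen's formula gives for $u\not\equiv-\infty$
\begin{equation}\label{jensen}
\lambda-o(1)\le\frac{d}{dy}\langle u\rangle_y\le\mu+o(1),\qquad
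\int_{0<|z|<\infty}|\Delta u|\le(\mu-\lambda+o(1))\,\delta\ell.
\end{equation}

For $N:\D\to[0,\infty)$, let $N^*$ be the function on $\X\setminus S$ obtained by taking the
supremum over all lifts. We say that $N$ has \emph{type $[\lambda,\mu]$} if two conditions hold.
First, for some fixed $\eps\in(0,1]$, on each hyperbolic disc of radius $\eps$ the function $N$
is within a factor $2$ of the norm of a holomorphic vector. Second, $N^*$ is locally bounded and
is $O(|t|^{m_\pp})$ at each $\pp\in S$, where
$\sum m_\pp\pp=\lambda\ell(z)_0-\mu\ell(z)_\infty-\mathfrak e$ with $\mathfrak e\ge0$ of degree
$O(\delta D)$.

\begin{lemma}\label{regular}
If $N$ has type $[\lambda,\mu]$, then there is a potential $u$ of the same type with
$|u-\log N^*|\le1$ outside a polar set.
\end{lemma}

\begin{proof}
Let $h_w$ be the holomorphic vector for the disc with centre $w$, let $d$ be the hyperbolic
distance, and put
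\[
\tilde u(\zeta)=\sup_{d(w,\zeta)<\eps}\bigl(\log\|h_w(\zeta)\|-8\eps^{-2}d(w,\zeta)^2\bigr).
\]
Then $|\tilde u-\log N|\le\log2$, and terms with $d(w,\zeta)\ge\eps/2$ do not affect the
supremum. So locally $\tilde u$ is a supremum of functions with Laplacian at least
$-C_\eps\rho^2dA$. Take the supremum over all lifts and let $u$ be its upper regularization.
Then $\Delta u\ge-C_\eps\rho^2dA$ outside $S$. Near $\pp\in S$ the measure $\rho^2dA$ has a
logarithmic potential which is bounded above. Hence the inequality extends across $\pp$ with the
additional term $m_\pp\pp$. Now apply \eqref{area}.
\end{proof}

The last lemma shows that potentials of separated types cannot be tied for the maximum too often.

\begin{lemma}\label{ties}
Let $\N$ be an annulus $y_1\le y\le y_2$ with $y_2-y_1\to\infty$, and let $I$ be a fixed finite
set. Let $U\not\equiv-\infty$ and $u_k^\pm$, $k\in I$, be potentials with $u_k^\pm\le U+O(1)$ on
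$\N$. Assume that $u_k^+$ has type $[\lambda_k,O(1)]$ and that $u_k^-$ has type $[O(1),\mu_k]$.
Let $i,j:\N\to I$ be measurable with $u_j^+\ge U-O(1)$ and $u_i^-\ge U-O(1)$ almost everywhere.
Then the mean of $\lambda_j-\mu_i$ over $\N$ is at most $o(1)$.
\end{lemma}

\begin{proof}
Let $t=(y_2-y_1)^{1/2}$ and $y_1+t\le y_0\le y_2-t$. Apply \eqref{jensen} to
$\max_k(u_k^+-\lambda_k(y-y_0-t))$ and to $\max_k(u_k^--\mu_k(y-y_0+t))$. For almost all $y_0$
we get
\[
\langle U\rangle_{y_0+t}\ge\langle U\rangle_{y_0}+t\langle\lambda_j\rangle_{y_0}-o(t),\qquad
\langle U\rangle_{y_0-t}\ge\langle U\rangle_{y_0}-t\langle\mu_i\rangle_{y_0}-o(t).
\]
Add these and integrate over $y_0$. As $\langle U\rangle_y$ has bounded slope, its second
difference has integral $O(t^2)$. Division by $t(y_2-y_1)=t^3$ gives the claim.
\end{proof}

\section{Proofs of Theorems~\ref{main} and~\ref{zero}}

We first deduce Theorem~\ref{main} from Theorem~\ref{zero}. Because of carries, relations between
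the numbers $\xi_s$ need not hold between the partial sums of $\sum a_iz^i$. We therefore
construct functions on a curve for which all the relations that we need do hold. It is convenient
to treat an ultrapower of $\Q$ like a function field, an idea which goes back to Robinson and
Roquette~\cite{RR}.

\begin{proof}[Proof of Theorem~\ref{main}]
We will find $\nu\ge32$, depending only on $\xi$ and $b$, such that for each $n$ the system
\begin{equation}\label{system}
\deg\alpha\le n,\qquad H(\alpha)\le b^M,\qquad|\xi-\alpha|\le b^{-\nu nM}
\end{equation}
has no algebraic solution $\alpha$ once the integer $M$ is large. Then $\xi$ is transcendental
and $w_n^*(\xi)\le\nu n$, so the theorem follows from \eqref{koksma}. Suppose that the claim fails
for some $n$. Passing to an ultrapower, we obtain a solution $\alpha$ of \eqref{system} with $M$
infinite.

\emph{Step 1: a valuation.} Let $\val y$ be the standard part of $-M^{-1}\log_b|y|$. It satisfies
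the ultrametric inequality. It is trivial on the field $k$ of those $y\in{}^*\Q$ for which
$M^{-1}\log H(y)$ is infinitesimal. All positions $s$ below are $O(M)$, and $\bar s$ is the
standard part of $s/M$. Let $\A$ be the $k$-span of the numbers $b^{-s}$, and let
$\A[\lambda,\mu]$ be the span of those with $\lambda\le\bar s\le\mu$. Finitely many of the
$b^{-s}$ can always be written as $b^{-s'}x$, with $\bar s'=0$ and $x$ in a free abelian group
$\G$ of powers of $b$ on which $\val$ is injective. The elements of $\G$ are linearly independent
over $k$, so Lemma~\ref{siegel} applies in $\A$.

For real $\eps\in(0,1)$ let $E_\eps$ be the span, over the fraction field of $\A$, of $1$ and
the $\xi_s$ with $s\in T_{\lfloor\eps M\rfloor}$. By Lemma~\ref{markers}(c) it is spanned by $1$
and at most $r_0$ numbers $w_e$ of height at most $b^{r_0\eps M}$. The space $E_\eps$ grows as
$\eps$ decreases, so it equals a fixed space $E$ for all small $\eps$. Let $E^m$ be the span of
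the products of $m$ elements of $E$. We will fix $\eps$ at the end of Step~4. Constants implied in
$O(\eps)$ may depend on $n$, $m$ and $E$, but not on $\eps$.

Let $\RR_m[\lambda,\mu]$ be the set of polynomials of degree at most $m$ in the $w_e$ with
coefficients in $\A[\lambda,\mu]$. Again by Lemma~\ref{markers}(c),
\begin{equation}\label{blocks}
\xi_{s'}-\xi_s\in\RR_1[\bar s,\bar s'+\eps],\qquad s<s'\text{ in }T_M.
\end{equation}
Elements of $\RR_m[0,\mu]$ have valuation at least $-O(\eps)$, and finitely many of them have a
common denominator at most $b^{(\mu+O(\eps))M}$. So the non-zero ones have valuation at most
$\mu+O(\eps)$.

\emph{Step 2: small values come from relations.} Let $y_1,\dots,y_h$ be distinct power products
of degree at most $m$ in the $w_e$, and let $G_1,\dots,G_h\in\A$ be not all zero. We claim that,
for a suitable constant $C$,
\begin{equation}\label{lift}
\begin{gathered}
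\val\sum G_iy_i>\min\val G_i+C\eps\quad\text{implies}\\
\sum P_iy_i=0\ \text{ for some }P_i\in\A[0,C\eps],\text{ not all zero.}
\end{gathered}
\end{equation}
We may assume $\val G_1=\min\val G_i=0$. Take the $P_i$ from \eqref{pade}, with $B$ a large
multiple of $\eps$. The identity
\[
G_1\sum P_iy_i=P_1\sum G_iy_i+\sum(P_iG_1-P_1G_i)y_i
\]
shows that $\val\sum P_iy_i\ge\min(C\eps,(h+1)B-O(\eps))$. This sum lies in $\RR_m[0,hB]$, so it
vanishes if $B/\eps$ and then $C$ are large. This proves \eqref{lift}.

Choose a basis of $E^m$ among the power products. Apply \eqref{lift} to the basis together with
any one further power product. We obtain a non-zero $\Lambda_m\in\A[0,O(\eps)]$ such that all
elements of $\Lambda_m\RR_m[0,\infty)$ have coordinates in $\A[0,\infty)$. Applying \eqref{lift}
to the basis itself, we conclude that
\begin{equation}\label{order}
f\in\RR_m[0,\infty),\quad\val f\ge\lambda\qquad\Longrightarrow\qquad
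\Lambda_mf\in\RR_m[\lambda-O(\eps),\infty).
\end{equation}

\emph{Step 3: an equation for $\alpha$.} Fix $s_*\in T_M$ with $\bar s_*\ge\nu n$ and put
$\xi_*=\xi_{s_*}$, so that $\val(\xi_*-\alpha)\ge\nu n$. Since $\dim E^m$ grows polynomially,
there is $m$, independent of $\eps$, with $\dim E^{m+8n}\le2\dim E^m$. We look for a polynomial
$P(Y)$ of degree at most $8n$ whose coefficients have coordinates in $\A[0,8]$ with respect to the
basis of $E^m$. Apply Lemma~\ref{siegel} with $B=8$, $j=1$, $j'=4n$ to the coordinates of
$\Lambda_{m+8n}P(\xi_*)$. We obtain $P\ne0$ with $\val P(\xi_*)\ge32n-O(\eps)$, and so
$\val P(\alpha)\ge31n$. After clearing denominators, $P$ has height at most $b^{9M}$. If
$P(\alpha)\neq0$, Liouville's inequality would give $\val P(\alpha)\le9n+8n$. Hence $P(\alpha)=0$.

The squarefree part $P_0$ of $P$ is, up to a scalar, the polynomial of least degree for which
$P_0P'=P_1P$ is solvable in a polynomial $P_1$. By Cramer's rule we may take its coefficients in
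$\RR_{16nm}[0,128n]$. As $P_0(\alpha)=0$, we have $\val P_0(\xi_*)\ge\nu n-O(\eps)$. With
$m'=16nm+8n$, statement \eqref{order} gives
\begin{equation}\label{contact}
\Lambda_{m'}P_0(\xi_*)\in\RR_{m'}[\nu n-1,\infty).
\end{equation}

\emph{Step 4: passage to a curve.} Let $w_1,\dots,w_d$ be a transcendence basis over $\A$, chosen
among the $w_e$. We have $\dim E^j=O(j^d)$. So $w_1,\dots,w_d$ and any further $w_e$ satisfy a
non-trivial polynomial relation of degree bounded independently of $\eps$. By \eqref{lift} we may
take its coefficients in $\A[0,O(\eps)]$.

Steps 4 and 5 involve finitely many numbers and identities. All these numbers lie in a ring
$\mathcal O[\G][(w_e)_e]$, where $\mathcal O$ is a finitely generated subring of
$k[w_1,\dots,w_d]$ and $\G$ is as in Step~1. Here $\mathcal O[\G]$ is a Laurent polynomial ring.
Evaluation at almost any index of the ultrapower is a homomorphism $\mathcal O\to\Q$, and it takes
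powers of $b$ to powers of $b$. For a large integer $L$, extend it to $\mathcal O[\G]$ by sending
each element $x$ of a basis of $\G$ to $z^{\lfloor L\val x\rfloor}$. Any prescribed non-zero
element has non-zero image if the index is suitable and $L$ is large. By~\cite[Proposition~5.23]{AM}
we can therefore extend the map to a homomorphism
\[
\phi:\mathcal O[\G][(w_e)_e]\longrightarrow\overline{\C(z)}
\]
which keeps any prescribed finite set of non-zero elements non-zero. In particular we arrange that
$\phi(\Lambda_{m'})\neq0$, that the relations above stay non-trivial, and that $\phi(P_0)$ is a
separable divisor of $\phi(P)\ne0$ of the same degree as $P_0$.

Let $\X$ be the curve with function field $\C(z,(\phi(w_e))_e)$. Each $\phi(b^{-s})$ that occurs
is a monomial with $\deg_z\phi(b^{-s})=L\bar s+O(1)$ as $L\to\infty$. Each $\phi(w_e)$ satisfies an
equation of bounded degree whose coefficients have degree $O(\eps L)$ in $z$. So $\phi(w_e)$ has
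$O(\eps\delta L)$ poles, and $z$ has $O(\eps L)$ critical values. We now fix $\eps$ small enough
for the previous steps, and so that $z$ has at most $L$ critical values and $m'$ times the total
number of these poles is at most $\delta L$. From here on, implied constants are absolute.

There is $\dd$ of degree $O(\delta L)$ such that the elements of $\RR_{m'}[\lambda,\mu]$ that we
use go to functions of range $[L(\lambda+1),L(\mu-1)]$. At a point $\pp$ write
$\phi(P_0)=\gamma F_0$, where the coefficients of $F_0$ are regular at $\pp$ and do not all vanish
there. Let $a_\pp$ and $a'_\pp$ be the orders of the leading coefficient of $F_0$ and of
$\operatorname{Res}(F_0,F_0')$. By Gauss's lemma the height $-\sum_\pp\ord_\pp\gamma$ of
$\phi(P_0)$ is at most that of $\phi(P)$, which is $O(\delta L)$. Hence
\[
\sum a_\pp=O(\delta L),\qquad\sum a'_\pp=O(\delta nL),\qquad
\sum\max(0,\ord_\pp\gamma)=O(\delta nL).
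\]
The last bound holds because the leading coefficient of $\phi(P_0)$ has $O(\delta nL)$ zeros. Put
$\sigma=\phi(\xi_*)$, and let $\beta$ be a Puiseux root of $F_0$ closest to $\sigma$ at $\pp$. The
ultrametric inequality and the B\'ezout identity for the resultant give
\[
\ord_\pp(\sigma-\beta)\ge\ord_\pp F_0(\sigma)-\ord_\pp F_0'(\beta)\ge
\ord_\pp F_0(\sigma)-a'_\pp-8na_\pp.
\]
So by \eqref{contact}, after enlarging $\dd$ to degree $O(\delta nL)$, we have at every zero $\pp$
of $z$
\begin{equation}\label{close}
\ord_\pp(\sigma-\beta)\ge L(\nu n-1)\ord_\pp z-\ord_\pp\dd.
\end{equation}
Let $F$ be the monic least common multiple of $\phi(P_0)$ and $Y(Y-1)$. It also has height
$O(\delta L)$, so its roots are finite and distinct outside $O(\delta nL)$ points. Thus
$(\X,z,\dd,F)$ has size at most $D=c_0nL$, with $c_0$ absolute.

\emph{Step 5: choice of positions.} We choose large even integers $c_1,c_2,c_3$ and then $\nu$, in
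this order and depending only on $\xi$ and $b$. The positions selected below lie in $T_M$ and do
not depend on $\eps$ or $\phi$, so we may assume that they were included in Step~4.

Let $N=c_jnM$ with $j\in\{1,2\}$. By Lemma~\ref{markers} there are $s<s+t\le r_0^2N$ in $T_N$ at
which the same factor of length $N$ starts. Choose $e\in[N/3,N/2]$ with $s+e\in T_M$. Then also
$s+t+e\in T_M$. The number $A=\xi_{s+t}-b^{-t}\xi_s$ satisfies
\begin{equation}\label{rep}
(1-b^{-t})\xi_*-A=(\xi_*-\xi_{s+t+e})-b^{-t}(\xi_*-\xi_{s+e}).
\end{equation}
The rational number $\eta_j=A/(1-b^{-t})$ has denominator at most $b^{r_0^2N}$, and its distance
from $\xi$ is at most a constant times $b^{-N/3}$. Since $\xi$ is irrational and not a Liouville
number, $\eta_1\ne\eta_2$ if $c_2/c_1$ is large. So we may assume $\phi(\eta_1)\ne\phi(\eta_2)$,
where $\phi(\eta_j)$ means $\phi(A)/(1-\phi(b^{-t}))$.

Now let $N=c_3nM$, $K_1=K(b,1)$, $r=\max(r_0^{r_0},3K_1r_0^2)$ and $K_2=K(b,r)$. Consider the first
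$r_0K_2+1$ elements of $T_N$. Suppose first that two of them, $s$ and $s+p$, start the same factor
of length $N$, with $0<p\le N/(2K_1)$. That factor has period $p$. Replace $p$ by a multiple in
$(N/(4K_1),N/(2K_1)]$, and put $K=K_1$ and $s_i=s+ip$ for $0\le i\le K$. These positions lie in
$T_{N/2}$ and cut out equal words. If there is no such pair, put $K=K_2$ and let $s_0,\dots,s_K$ be
every $r_0$-th element. Then $N/(2K_1)\le s_{i+1}-s_i\le r_0^2N$, and at most $r_0^{r_0}$ different
words are cut out.

In both cases put $x_i=\phi(b^{-s_i})$, $\sigma_i=\phi(\xi_{s_i})$ and
$\ell=\min\deg_z(x_{i+1}/x_i)$. Then $\ell\ge c_3nL/(5K_1)\ge KD$. Condition (i) of
Theorem~\ref{zero} follows from \eqref{blocks}, with $1$ in place of $r$ in the first case.
Condition (ii) follows from \eqref{blocks} and \eqref{close} if $\nu$ is large. We obtain $R$ of
degree at most $C_0\delta D$ with $R\equiv\sigma\pmod{z^\ell}$.

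Return to \eqref{rep} for $j=1$ or $j=2$. If $c_3$ is large, then
$\ell\ge L(\bar s+\bar t+\bar e)$. By \eqref{blocks} and \eqref{rep}, the function
$f=(1-\phi(b^{-t}))R-\phi(A)$ is zero or satisfies
\[
\dv f\ge L(\bar s+\bar t+\bar e)(z)_0-L(\bar s+\bar t)(z)_\infty-2\dd-(R)_\infty.
\]
The right side has degree at least $\delta nL(c_1/3-(C_0+2)c_0)$, which is positive for large
$c_1$. So $f=0$, and $\phi(\eta_1)=R=\phi(\eta_2)$. This is a contradiction.
\end{proof}

It remains to prove Theorem~\ref{zero}. Here is the plan. We assume that there are counterexamples
with $K\to\infty$, and we choose a circle on which the monomials $X_v$ have modulus $1$ on average.
\begin{itemize}
\item If $R$ is close to some $\sigma_i$, then $\tau_R$ vanishes at $z=0$ to almost the same order
to which it grows at $z=\infty$. So its type is a short interval.
\item If the numbers $\log|X_v|$ stay bounded on the circle, then we may treat $V$ as linear. This
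leads to an approximate linear relation between independent series, which Pad\'e approximants
exclude.
\item If they are unbounded, then one block dominates a long stretch of the word on a fixed
proportion of an annulus. The near linearity of $V$ forces distant copies of this stretch to have
almost the same logarithmic derivative there, which is impossible.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{zero}]
Take $C_0$ from Lemma~\ref{motion}. Suppose that for fixed $b,r$ there is a counterexample for
every $K$. All limits are taken along a non-principal ultrafilter on the values of $K$, and
assertions are meant for almost all $K$. We have $D=o(\ell)$, so Section~\ref{pot} applies. For a
monomial $x$ put $d(x)=\deg_zx/\ell$.

\emph{Preparations.} Let $\kappa$ be fixed. Let $q\ne0$ be a Laurent polynomial in $z$ with
exponents in $[-\kappa\ell,\kappa\ell]$, and let $f$ have range $[-\kappa\ell,\kappa\ell]$. We claim
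that for $i\ge2\kappa+1$
\begin{equation}\label{type}
R=\sigma_i+\frac{x_if}{q}\quad\Longrightarrow\quad\tau_R\ne0,\text{ and }
\Bigl|\frac{q^2\tau_R}{x_i}\Bigr|\text{ has type }[-2\kappa,2\kappa].
\end{equation}
Indeed $R\equiv\sigma_K\pmod{z^\ell}$. As we have a counterexample, Lemma~\ref{motion}(d) gives
$\tau_R\ne0$. The type follows from Lemma~\ref{motion}(c) and (e). In (e) we use the root from (ii)
at the zeros of $z$, and the root $0$ at the other points of $S$.

The indices $v$ in (i) form words which converge to an infinite word. Choose a minimal subshift
among the limit points of its shifts, and in it a word $\mathbf u$ which is generic for an ergodic
measure. Cutting $\mathbf u$ before each occurrence of a non-empty prefix gives finitely many
pieces, the \emph{return words} to that prefix. A word $w$ has a pair $(X_w,W_w)$ obtained by
concatenation. The $X_w$ of the return words, viewed as sequences in $K$, generate a free abelian
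group. Choose a prefix for which its rank is minimal, and use its return words as new letters.
After enlarging $r$, the following holds.
\begin{itemize}
\item The word $\mathbf u=u_0u_1\cdots$ is uniformly recurrent, its letters have frequencies $f_v$,
and the pairs $(X_v,W_v)$ satisfy (i).
\item We have $W_v\equiv W_{v'}\pmod{z^\ell}$ for all $v,v'$, because all return words begin with
the same old letter.
\item The return words to any prefix generate a subgroup of finite index in the group $\G$ generated
by the $X_v$.
\end{itemize}
Every prefix of $\mathbf u$ occurs in our counterexamples at arbitrarily large fixed positions. We
will use one long prefix. Choose a late occurrence of it, with initial monomial $x_*$. Divide the
$\sigma_i$ and $x_i$ by $x_*$, renumber them, and replace $\tau_R$ by $\tau_{x_*R}/x_*$. This replaces
$V(Y)$ by $V(x_*Y)/x_*-(\deg_zx_*)Y$. It preserves \eqref{type} and Lemma~\ref{motion}(b),(c), and
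these are the only facts about $\tau$ that we use below. Now
\[
x_i=X_{u_0}\cdots X_{u_{i-1}},\qquad\sigma_{i+1}-\sigma_i=x_iW_{u_i},
\]
and \eqref{type} holds for all $i\ge0$ in the prefix. Choose $\varrho$ so that
\[
\log|X_v|=\omega_v+d(X_v)\,y\qquad\text{with}\qquad\sum_vf_v\omega_v=0,
\]
and put $\Omega=\max_v|\omega_v|$.

\medskip
\emph{Case 1: $\Omega$ is bounded.} An element of $\G$ of degree zero is a power of $b$ with bounded
exponent, hence a fixed rational number. Let $\G_1$ be a complement to the subgroup of these
elements. Put $\A=\R[\G_1]$ and $\val x=\lim d(x)$, and let $\partial$ be the derivation with
$\partial x=(\val x)x$. Elements $f$ of $\A$ are also functions of $z$, and
$\theta f=\ell(\partial f+o(1))$ for bounded $y$. Consider the formal series
\[
S_v=\sum_{u_i=v}x_i.
\]
Let $j$ run over a maximal set of letters such that $1$ and the $S_j$ are linearly independent over
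$\A$. Then $QS_v=p_{v0}+\sum_jp_{vj}S_j$ for all $v$, with coefficients in $\A$ and $Q\ne0$.

The entries of the vector $\mathbf F=(1,(S_j)_j,(\partial S_j)_j)$ are linearly independent over
$\A$ as well. Indeed a relation has the form $\partial G=G'$, where $G=\sum p_jS_j$ and $G'$ is an
$\A$-combination of $1$ and the $S_j$. Let $x\in\G_1$ have large value and occur in $G$. Only a
bounded window of consecutive indices $i$ contributes to the coefficients of $x$ in $G$ and $G'$.
The letters in this window determine the ratio of these coefficients up to finitely many
possibilities. This ratio equals $\val x$. Hence $G\in\A$, so all $p_j$ vanish and the relation is
trivial.

Let the superscript $(k)$ denote truncation of a series to the indices $i<k$. Put
\[
U=\sigma_0+\sum_v\frac{W_vp_{v0}}Q,\qquad W'_j=\sum_v\frac{W_vp_{vj}}Q,\qquad
R_k=U+\sum_jW'_jS_j^{(k)}.
\]
The element $p_{v0}+\sum_jp_{vj}S_j^{(k)}-QS_v^{(k)}$ is supported within a bounded distance of
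$\val x_k$. So there is $\kappa$, independent of $k$, such that \eqref{type} with $q=Q$ applies to
$R_k$ for $i=k$, and to $U$ and $U+W'_j$ for $i=0$. Define
\[
\mathbf c=Q^2\bigl(\tau_U,\ (\tau_{U+W'_j}-\tau_U)_j,\ (\ell W'_j)_j\bigr),\qquad
N_1=\max\bigl(\|\mathbf c\|,\,|Q^2\tau_{R_k}/x_k|\bigr).
\]
Then $N_1$ is non-zero and has type $[-2\kappa,2\kappa]$. For fixed $k$ and bounded $y$,
Lemma~\ref{motion}(b) gives
\begin{equation}\label{linear}
Q^2\tau_{R_k}=\mathbf c\cdot\mathbf F^{(k)}+O\bigl((\rho/\ell+o(1))\|\mathbf c\|\bigr).
\end{equation}

Let $h$ be the length of $\mathbf F$ and $B_0=4\kappa+1$. The vectors given by \eqref{pade} for
$\mathbf F$ and all $B\ge B_0$ have rank $h$. For if a linear form $\lambda$ over $\A$ annihilated
them all, then $\val\lambda(\mathbf F)\ge B-O(1)$ for arbitrarily large $B$, so $\lambda=0$. Take $h$
independent ones and divide each by an element of $\G_1$ of value $hB$. We obtain a square matrix
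$\Pi$ over $\A$ with $\det\Pi\ne0$, whose entries are supported in $(-\infty,0)$. If $\Pi_1$ is its
first column, then the entries of $\Pi-\Pi_1\mathbf F$ have valuation at least $B_0$. Choose $k$ so
that the entries of $x_k\Pi$ have valuation at least $B_0$. The same then holds for
$\Pi-\Pi_1\mathbf F^{(k)}$.

Let $A$ be large and let $\eta>0$ be small in terms of $A$. Below, $C$ denotes constants independent
of $A$ and $\eta$. Put
\[
N_2=\max\bigl(\|\Pi\mathbf c\|,\ \eta\|\mathbf c\|,\ \eta\|\mathbf c/x_k\|\bigr).
\]
We have $\|\Pi\|\le C\max(1,|x_k|^{-1})$ everywhere. On hyperbolic discs of radius $\eps$, the vector
$\mathbf c$ is holomorphic up to an error $O(\eps\|\mathbf c\|)$. Taking $\eps$ small in terms of
$\eta$, we see that $N_2$ has type $[O(1),2\kappa]$.

By \eqref{area} there are $y_1\in[0,1]$ and $y_2\in[-A-1,-A]$ at which
$\langle\rho/\ell\rangle=o(1)$. By \eqref{linear},
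\[
N_1\le\frac{C(1+\rho/\ell)}{|\det\Pi|}\,N_2\quad\text{for }y=y_1,\qquad
N_2\le Ce^{-B_0A}\bigl(1+O(\rho/\ell)\bigr)N_1\quad\text{for }y=y_2.
\]
The terms of $\det\Pi$ have distinct degrees in $z$, so Jensen's formula gives
$\langle\log|\det\Pi|\rangle_{y_1}\ge-C$. Hence the mean of $\log(N_2^*/N_1^*)$ increases by at least
$B_0A-C$ between $y_2$ and $y_1$. By Lemma~\ref{regular} and \eqref{jensen} it increases by at most
$4\kappa A+C$. This is a contradiction for large $A$.

\medskip
\emph{Case 2: $\Omega\to\infty$.} Put $\bar\omega_v=\lim\omega_v/\Omega$ and extend this additively
to words. It defines a non-zero homomorphism on $\G$. Let $Z_0$ be a prefix of $\mathbf u$ of length
$m_0\ge96r^2$ which contains every letter. By the finite index property, $\bar\omega$ does not vanish
on all return words to $Z_0$. Each of them recurs with bounded gaps, and $\sum f_v\bar\omega_v=0$. So
there are return words $w_+,w_-$ and $c\in(0,1]$ with $\pm\bar\omega(w_\pm)\ge2c$. Let
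$Z=v_0\cdots v_{m-1}$ be a factor of $\mathbf u$ which begins with $w_+Z_0$ and ends with $w_-Z_0$.
Put $\chi_i=X_{v_0}\cdots X_{v_{i-1}}$ for $0\le i\le m$.

For a small fixed $\eta>0$ let $\N$ be the annulus $\eta\Omega\le y\le2\eta\Omega$. In the limit,
the $\Omega^{-1}\log|\chi_i|$ are affine functions of $y/\Omega$ with distinct slopes. So there is an
index $g$, the same for all small $\eta$, such that on $\N$
\begin{equation}\label{heights}
|\chi_i|=o(|\chi_g|)\quad(i\ne g),\qquad|X_{w_+}|\ge e^{c\Omega},\qquad|X_{w_-}|\le e^{-c\Omega}.
\end{equation}
In particular $0<g<m$. Let $v_+=v_g$ and $v_-=v_{g-1}$, and put
\[
C^\pm=\frac{W_{v_\pm}}{1-X_{v_\pm}},\qquad W_v^\pm=W_v-(1-X_v)C^\pm,\qquad
B_i^\pm=\chi_iW_{v_i}^\pm.
\]
Further put $R_i=\sigma_i+x_iC^+$ and $q=1-X_{v_+}$. Then $R_{i+1}-R_i=x_iW^+_{u_i}$, and
\eqref{type} applies to $R_i$ with $\kappa=r$. The $W_v^+$ are not all zero. Otherwise $R_0=R_m$, and
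the two types that \eqref{type} gives for $|q^2\tau_{R_0}|$ would contradict \eqref{jensen}. Let
\[
G=\sum_{i<m}B_i^+,\qquad B=\max_{i<m}|B_i^+|,\qquad W=\Bigl(\sum_v|W_v^+|^2\Bigr)^{1/2}.
\]

\emph{Claim A: $|G|\ge B/2$ on a proportion at least $1/(3r)-o(1)$ of $\N$.}

We have $B_g^+=B_{g-1}^-=0$ and $B_i^+-B_i^-=(\chi_i-\chi_{i+1})(C^--C^+)$. By \eqref{heights}, both
$|B_{g-1}^+|$ and $|B_g^-|$ are $(1+o(1))|\chi_g(C^--C^+)|$ on $\N$. Hence $B_i^+-B_i^-=o(B)$ for
$i\ne g-1,g$. For $i\in I=\{0,\dots,m-1\}\setminus\{g\}$ put $i'=g$ if $i=g-1$, and $i'=i$ otherwise.
The functions
\[
f_i^+=qB_i^+,\qquad f_i^-=(1-X_{v_-}^{-1})B_{i'}^-
\]
satisfy $|f_i^\pm|=|B_i^+|+o(B)$ on $\N$. Since $W_v\equiv W_{v_+}\pmod{z^\ell}$, the potential
$\log|f_i^+|$ has type $[\lambda_i,O(1)]$ with $\lambda_i=d(\chi_i)+1$. The potential $\log|f_i^-|$ has
type $[O(1),\mu_i]$ with $\mu_i=d(\chi_{i'+1})$.

At each point let $i$ and $j$ be the least and the greatest index $k\in I$ with $|B_k^+|\ge B/(2m)$.
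Then $\lambda_j-\mu_i\ge1$ if $i<j$, and $\lambda_j-\mu_i\ge-2r$ if $i=j$. Apply Lemma~\ref{ties} with
$U=\max_k\log|f_k^+|$. It shows that $i=j$ on a proportion at least $1/(2r+1)-o(1)$ of $\N$. At such
points $|G|\ge B/2$, which proves Claim~A.

Let $h_1<\dots<h_J$ be the first $J$ occurrences of $Z$ in $\mathbf u$, with $J$ large and fixed.
Their gaps are bounded independently of $J$. For $i\in\{0,m_0,m-m_0,m\}$ put
\[
N_i=\max_{j\le J}\,\bigl|q^2\tau_{R_{h_j+i}}/x_{h_j}\bigr|,
\]
and let $N$ be the maximum of these four functions. By \eqref{type}, $N_i$ has type
$[d(\chi_i)-2r,\,d(\chi_i)+2r]$. Note that this type does not depend on $J$.

\emph{Claim B: $N^*=O(e^{-c\Omega/2}\ell|G|)$ and $|G|\ge B/2$ on a proportion at least $1/(5r)$ of
$\N$.}

Apply Lemma~\ref{ties} to the two potentials which Lemma~\ref{regular} attaches to $N_0$ and
$N_{m_0}$, with $u_k^+=u_k^-$ and with $U$ their maximum. It shows that
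$1/2\le N_0^*/N_{m_0}^*\le2$ holds on a proportion at most $4r/m_0+o(1)$ of $\N$. The same is true for
$N_{m-m_0}$ and $N_m$. We remove these two sets from the set in Claim~A. A proportion at least
$1/(4r)-o(1)$ remains.

Let $\varphi$ be the sum of the first $m_0$ terms of $G$, divided by $G$. By \eqref{heights} each of
these terms is at most $e^{-c\Omega}B$, because its product with $X_{w_+}$ is again a term of $G$. So
$\varphi=O(e^{-c\Omega})$ on the remaining set. Since $\varphi$ has degree $O(\delta\ell)$, the integral
of $|\theta\varphi|^2dA$ over this set is $O(\delta\ell e^{-2c\Omega})$. The area of $\N$ is
$2\pi\delta\eta\Omega/\ell$. So, using \eqref{area} too, after removing a proportion $o(1)$ we have
$|\theta\varphi|\le\ell e^{-c\Omega/2}$ and $\rho\le\ell$.

Write $R,R',R''$ for $R_{h_j},R_{h_j+m_0},R_{h_j+m}$. Then $R'=R+\varphi(R''-R)$ and $R''-R=x_{h_j}G$.
On every lift, Lemma~\ref{motion}(b) gives
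\[
|\tau_{R'}-\tau_R-\varphi(\tau_{R''}-\tau_R)|\le|x_{h_j}G|\,
\Bigl(|\theta\varphi|+C\rho|\varphi|\bigl(1+\bigl|\log|\varphi|\bigr|\bigr)\Bigr).
\]
As $|q|\to1$ on $\N$, we conclude that
\[
\max(N_0^*,N_{m_0}^*)\le2|N_0^*-N_{m_0}^*|=O\bigl(e^{-c\Omega/2}(N^*+\ell|G|)\bigr).
\]
The same argument, with the last $m_0$ terms of $G$ and with $w_-$, gives this bound for
$\max(N_{m-m_0}^*,N_m^*)$. Absorbing $N^*$ into the left side proves Claim~B.

We now derive a contradiction. The constants $C_1,\dots,C_4$ below depend on $Z$, but not on $\eta$
or $J$. Since $Z$ contains every letter, we can choose $C_1$ with $B/2\ge e^{(1-C_1)\Omega}W$ for
$|y|\le2\Omega$. Let $u$ be the potential attached to $N$, and put
\[
\psi=\max\Bigl(0,\ \min\Bigl(\Omega,\ \ 2\Omega-|y|,\ \ \log|\ell q^2G|-u-\frac{c\Omega}4,\ \
\log\frac{|G|}W+C_1\Omega\Bigr)\Bigr).
\]
This is a difference of two potentials whose types are bounded in terms of $Z$. By \eqref{jensen},
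\begin{equation}\label{psi}
\Bigl|\frac d{dy}\langle\psi\rangle_y\Bigr|\le C_2,\qquad\int|\Delta\psi|\le C_3\delta\ell.
\end{equation}
By Claim~B the mean of $\psi$ over $\N$ is at least $c\Omega/(25r)$. We fix $\eta$ with
$3C_2\eta\le c/(50r)$. Then
\begin{equation}\label{mean}
\langle\psi\rangle_y\ge\frac{c\Omega}{50r},\qquad|y|\le\eta\Omega.
\end{equation}

Let $\mathbf x=(x_{h_j})_{j\le J}$. Let $\mathbf G$ be the vector formed by all
$R_{h_j+m}-R_{h_j}=x_{h_j}G$ and all $R_{h_{j+1}}-R_{h_j}$. With Euclidean norms, put
\[
f=\log\|\mathbf G\|-\log\|\mathbf x\|-\log W.
\]
The entries of $\mathbf G$ are combinations of the $W_v^+$ whose coefficients are Laurent polynomials
in $z$, and $|G|\ge e^{-C_1\Omega}W$ on the support of $\psi$. So $f$ is smooth near this support. As
the gaps $h_{j+1}-h_j$ are bounded, $|f|\le C_4\Omega$ on it. By \eqref{psi},
\begin{equation}\label{lower}
\int\psi\,\Delta f=\int f\,\Delta\psi\ge-C_3C_4\,\Omega\delta\ell.
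\end{equation}

Almost everywhere on $\{\psi>0\}$, each $R\in\{R_{h_j},R_{h_j+m}\}$ satisfies
$\tau_R=O(e^{-c\Omega/4}\ell\|\mathbf G\|)$. The values of all these $R$ lie in a disc of radius
$J\|\mathbf G\|$. By Lemma~\ref{motion}(b) there is therefore, at each such point, a scalar $a$ with
\[
\theta\mathbf G=a\mathbf G+O\bigl((\rho+\ell e^{-c\Omega/4})\|\mathbf G\|\bigr).
\]
So the density $\pi^{-1}\|\mathbf G\wedge\theta\mathbf G\|^2/\|\mathbf G\|^4$ of
$\Delta\log\|\mathbf G\|$ is $O(\rho^2+\ell^2e^{-c\Omega/2})$ there. By \eqref{area} its integral over
$\{\psi>0\}$ is $o(\delta\ell)$. The density of $\Delta\log W$ is non-negative. Hence
\begin{equation}\label{upper}
\int\psi\,\Delta f\le o(\Omega\delta\ell)-\int\psi\,\Delta\log\|\mathbf x\|.
\end{equation}

Finally, $\Theta=\log\|\mathbf x/x_{h_1}\|$ is a non-negative convex function of $y$. The letters have
frequencies $f_v$, and $\sum f_v\omega_v=0$. So there are numbers $\eps_J$, independent of $K$ and
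tending to $0$ as $J\to\infty$, with
\[
\Theta(0)\le\eps_JJ\Omega,\qquad\Theta(\eta\Omega)\ge\bigl((J-1)\eta-\eps_JJ\bigr)\Omega.
\]
For large $J$ the slope of $\Theta$ therefore increases by at least $J/2$ on $|y|\le\eta\Omega$. Thus
$\Delta\log\|\mathbf x\|$ has mass at least $J\delta\ell/2$ there. By \eqref{mean}, the last integral in
\eqref{upper} is at least $cJ\Omega\delta\ell/(100r)$. For large $J$ this contradicts \eqref{lower}, and
the proof is complete.
\end{proof}

\end{document}
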